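\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath,amsfonts,times}
\usepackage[paper=a4paper, margin=2.5cm]{geometry}

\def \RR {\mathbb R}
\def \ZZ {\mathbb Z}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \Var {\mathrm{Var}}
\def \Div {\mathrm{div}\,}
\def \tr {\mathrm{tr}}
\def \eps {\varepsilon}
\def \GG {\mathcal G}
\def \CC {\mathcal C}
\def \CZ {\mathcal C_{\mathbb Z}}
\def \one {\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Domain walls and disorder chaos for a surface\\ on a random substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the zero-temperature chaos exponent of a two-dimensional short-range glass, the solid-on-solid model on a disordered substrate. Up to logarithmic factors, a domain wall in a box of size $L$ survives Gaussian perturbations smaller than $L^{-5/8}$, and larger ones replace it by an almost orthogonal wall. This confirms the scaling law of Bray and Moore for this model. We also show that the wall is exactly a loop-erased random walk, so that its scaling limit is conformally invariant. The argument builds on Eldan's idea of conditioning on the ground state \cite{Eldan}.
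\end{abstract}

\section{Introduction}

We study the following model of a crystal surface growing on a disordered substrate. Fix an integer $L\ge 2$ and divide $[-L,L]^2$ into unit squares. Each square $x$ carries a substrate height $a_x$, and these heights are independent and uniform in $[0,1]$. A configuration places an integer number $k_x$ of layers above each square. Its energy is
$$
\frac12\sum_{x\sim y}\bigl(k_x+a_x-k_y-a_y\bigr)^2,
$$
where the sum runs over pairs of adjacent squares.

Domain walls are best described through height differences. Put $\Lambda=\{-L+1,\dots,L-1\}^2$. Let $\GG=(V,E)$ be the graph formed by the lattice edges that have an endpoint in $\Lambda$, with all endpoints outside $\Lambda$ merged into one vertex $\rho$. The faces of $\GG$ are our squares. A \emph{flow} is an antisymmetric function on directed edges, and its divergence at a vertex is the total flow leaving that vertex. Norms and scalar products count each edge once.

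For a directed edge $e$, let $n(e)$ be the value of $k$ to the left of $e$ minus its value to the right, and define $b(e)$ from $a$ in the same way. Then $n$ ranges over all integer flows of zero divergence, and the energy is
$$
H(n;b)=\tfrac12\|n+b\|^2 .
$$
A screw dislocation at $v\in\Lambda$ forces the height differences around $v$ to add up to one. Accordingly, for $v\in V$ we set
$$
n_v(b):=\arg\min\bigl\{H(n;b):\ n \mbox{ an integer flow},\ \Div n=\one_v-\one_\rho\bigr\}.
$$
Thus $n_\rho$ is the ground state, and $n_v$ is the ground state with a dislocation at $v$. The \emph{domain wall} created by the dislocation, and its energy, are
$$
\gamma_v(b):=n_v(b)-n_\rho(b),\qquad W_v(b):=H(n_v(b);b)-H(n_\rho(b);b).
$$
We will see that $\gamma_v$ is almost surely the unit flow along a simple path from $v$ to the boundary, and we identify it with this path. Write $o$ for the origin, $\gamma=\gamma_o(b)$ and $W=W_o(b)$, and let $|\gamma|$ be the number of edges of $\gamma$. Our question is: \\

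\emph{How much noise does it take to move a domain wall?} \\

\noindent Let $\xi$ be a flow whose values on different edges are independent standard Gaussians, independent of $b$. For $\delta>0$ put
$$
b^\delta=b+\delta\xi,\qquad \gamma^\delta=\gamma_o(b^\delta).
$$
The walls $\gamma$ and $\gamma^\delta$ have the same law (see Section \ref{sec:cell}). Their \emph{overlap} $\langle\gamma,\gamma^\delta\rangle$ is the number of edges that they traverse in the same direction, minus the number that they traverse in opposite directions.

Bray and Moore \cite{BrayMoore} proposed a general answer. If a wall has about $L^{d_s}$ bonds and energy about $L^\theta$, then the noise changes its energy by about $\delta L^{d_s/2}$. The wall should therefore be lost exactly when $\delta$ exceeds $L^{-\zeta}$, where
\begin{equation}\label{eq:BM}
\zeta=d_s/2-\theta .
\end{equation}
We prove this for the present model, with $d_s=5/4$, $\theta=0$ and $\zeta=5/8$. Throughout, $c$ and $C$ are positive universal constants, and $\asymp$ means equality up to such constants.

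\begin{theorem}\label{thm:main}
We have $\EE|\gamma|\asymp L^{5/4}$ and $\EE W\asymp\log L$. Moreover, for all $L\ge2$ and $\delta\in(0,1]$,
\begin{align}
\frac{\EE\|\gamma^\delta-\gamma\|_1}{\EE|\gamma|}&\le C\,\delta L^{5/8}(\log L)^{7/2},\label{eq:stable}\\
\frac{\EE|\langle\gamma,\gamma^\delta\rangle|}{\EE|\gamma|}&\le C\left(\frac{\log L}{\delta L^{5/8}}\right)^{1/2}.\label{eq:chaos}
\end{align}
\end{theorem}

\begin{remark}
The overlap is the covariance of the energies that a fresh Gaussian perturbation assigns to the two walls. It is thus the quantity through which chaos is defined in \cite{Chatterjee08,Eldan}, and \eqref{eq:chaos} controls its absolute value. We do not prove that the number of common edges, counted regardless of direction, is $o(L^{5/4})$ above the threshold.
\end{remark}

The same threshold is visible in the ground state with no dislocation. Once it is passed, the perturbed ground state absorbs, on average, half of the old excitation $\gamma$.

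\begin{corollary}\label{cor:ground}
Fix $\zeta>0$ and take $\delta=L^{-\zeta}$. Then
$$
\lim_{L\to\infty}\frac{\EE\langle n_\rho(b^\delta)-n_\rho(b),\gamma\rangle}{\EE|\gamma|}=
\begin{cases}0,&\zeta>5/8,\\ 1/2,&\zeta<5/8.\end{cases}
$$
\end{corollary}

Behind these results is an exact description of the walls. It holds when the box is replaced by $L\Omega$, for any smooth Jordan domain $\Omega\ni0$. In that case $\GG$ is the component of the origin in the lattice cut along the boundary of $L\Omega$, with this boundary merged into $\rho$, and the surface lives on the faces of $\GG$.

\begin{theorem}\label{thm:ust}
The walls $(\gamma_v)_{v\in V}$ are the paths to $\rho$ in a uniform spanning tree of $\GG$. In particular, $\gamma$ has the law of the loop-erased random walk from the origin to the boundary. As $L\to\infty$, the time reversal of $L^{-1}\gamma$ converges in law, uniformly up to reparametrization, to radial $\mathrm{SLE}_2$ in $\Omega$, aimed at $0$ and started from a boundary point drawn from harmonic measure.
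\end{theorem}

\subsection{History and related work}

The model goes back to Toner and DiVincenzo \cite{TD}. It is a lattice version of the random-phase model of Cardy and Ostlund \cite{CO}, and a standard testing ground for theories of glassy phases, because its ground states can be computed by minimum-cost flow algorithms.

Rieger and Blasum \cite{RB} found numerically that its wall energy grows logarithmically, and studied the sensitivity of the ground state. Pfeiffer and Rieger \cite{PR} measured a fractal dimension of $1.27\pm0.02$ in their study of dislocations. Schwarz, Karrenbauer, Schehr and Rieger \cite{SKSR} obtained $d_s=1.25$ for boundary-induced walls, and examined chaos for another observable. On the rigorous side, Garban and Sep\'ulveda \cite{GS} proved delocalization at high temperature, and Dembin, Elboim, Hadas and Peled \cite{DEHP} bounded the heights of ground states for a class of models with periodic disorder. Neither work treats domain walls.

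The relation \eqref{eq:BM} belongs to the droplet theory of \cite{BrayMoore,FH}. The mathematical study of chaos was begun by Chatterjee \cite{Chatterjee08}, who tied it to small fluctuations of the optimal energy. He later proved ground-state chaos for the Edwards--Anderson model \cite{Chatterjee23}, with an exponent that is not expected to be sharp. The closest result to Theorem \ref{thm:main} is due to Ganguly and Hammond \cite{GH}, who located the onset of chaos, up to subpolynomial factors, for directed paths in Brownian last passage percolation. We know of no earlier proof of \eqref{eq:BM} for the domain walls of an undirected short-range model.

Whether zero-temperature domain walls are conformally invariant was asked, and tested numerically for spin glasses, in \cite{AHHM,BLM}. For our model, the authors of \cite{SKSR} saw the left-passage probabilities of $\mathrm{SLE}_4$ together with the dimension of $\mathrm{SLE}_2$, and concluded that their walls are not SLE. Remark \ref{rem:left} accounts for these left-passage probabilities. Loop-erased walks had been linked to periodic media in a different setting, that of depinning \cite{FLW}.

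The polytope at the center of our proof is known in combinatorics. The Voronoi cell of the lattice of integer flows was studied in \cite{BHN}. The decomposition of the associated torus into cells indexed by spanning trees is due to \cite{MZ,ABKS}, and de Jong and Shokrieh \cite{dJS} used a tiling of this kind to compute the second moment of the Voronoi cell. What we add is the identification of the tree with the domain walls, and the analysis of its response to noise.

\subsection{Proof sketch}

We start from the idea of \cite{Eldan}. The set of disorders for which a given configuration is the ground state is convex, and a symmetry of the disorder permutes these sets transitively. So one may assume that the ground state is a fixed configuration, and work with the disorder conditioned on a single convex set. In \cite{Eldan} the conditional law is then dominated by a translated Gaussian. Here it is the uniform measure on a polytope, and we can condition further, on all the walls. This cuts the polytope into boxes of equal volume, one for each spanning tree, and Theorem \ref{thm:ust} follows.

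For stability we turn the noise on gradually. The tree changes by one edge whenever the disorder crosses a face of a box, and a cycle of length $m$ is involved at a rate of order $\sqrt m$. Along the wall there are about $(L/r)^{5/4}$ relevant cycles of diameter $r$, each of length about $r^{5/4}$. The total length rerouted is therefore about $\delta\sum_r (L/r)^{5/4}r^{15/8}\asymp\delta L^{15/8}$, the sum being over dyadic $r$.

For chaos we condition on the unperturbed system and translate the Gaussian noise in the direction of its wall. The overlap is the derivative of the wall energy in this direction. That energy is a difference of two concave functions, and it is only logarithmically large, so its derivative is small most of the time. This step combines Chatterjee's principle with the convexity argument that is customary in proofs of the Ghirlanda--Guerra identities.

The method has limits. It needs zero temperature and a substrate that is uniform modulo one. The logarithmic factors in Theorem \ref{thm:main} are probably not necessary. Also, our noise acts on bonds, as in \cite{BrayMoore}; we do not treat independent perturbations of the heights $a_x$.

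\section{Preliminaries}

Except in Section \ref{sec:lerw}, $\GG=(V,E)$ may here be any finite connected graph with a root $\rho$. Parallel edges are allowed. Let $\tau$ be its number of spanning trees. For $g:V\to\RR$ and an edge directed from $v$ to $v'$, put $\nabla g(v,v')=g(v)-g(v')$, so that
$$
\langle\nabla g,f\rangle=\sum_v g(v)\,\Div f(v).
$$
Let $\CC$ be the space of flows of zero divergence, $\CZ$ the lattice of its integer points, and $P$ the orthogonal projection onto $\CC$. The orthogonal complement of $\CC$ consists of the gradients.

Spanning trees are always directed towards $\rho$, and $e_v$ denotes the tree edge leaving $v\ne\rho$. For a directed edge $e$ not in a tree $T$, let $C_e$ be the unit flow around the cycle of $T+e$, in the direction of $e$. We use three classical facts (see \cite{LP}).
\begin{itemize}
\item With one direction chosen for each $e\notin T$, the flows $C_e$ form a basis of $\CZ$. Their Gram determinant is $\tau$.
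\item (Directed matrix-tree theorem.) Given weights $w$ on directed edges, consider the operator $f\mapsto\bigl(\sum_{e\text{ from }v}w(e)\nabla f(e)\bigr)_{v\ne\rho}$ on functions that vanish at $\rho$. Its determinant is $\sum_T\prod_{v\neq\rho}w(e_v)$.
\item (Wilson's algorithm.) In a uniform spanning tree, the path from $v$ to $\rho$ is a loop-erased random walk. Given this path, the branch joining another vertex to it is the loop-erasure of a random walk stopped upon hitting it.
\end{itemize}

\subsection{A reduction to one convex cell}\label{sec:cell}

In a plane graph, taking differences across edges maps the real functions on faces onto $\CC$, and the integer ones onto $\CZ$. Hence our disorder $b$ is uniform on the torus $\CC/\CZ$. This is all that we assume about $b$ on a general graph.

For $m\in\CZ$ we have $n_v(b+m)=n_v(b)-m$, so $\gamma_v$ and $W_v$ are functions on the torus. Also, for any flow $x$, the product $\langle n,x-Px\rangle$ depends only on $\Div n$, and therefore $n_v(x)=n_v(Px)$. We may thus replace $b^\delta$ by $b+\delta P\xi$, and we do so from now on. This flow is again uniform on the torus, so $\gamma^\delta$ has the law of $\gamma$.

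The set of disorders whose ground state is zero is the convex polytope
$$
S=\{j\in\CC:\ \|j\|\le\|j+m\|\ \mbox{ for all } m\in\CZ\}.
$$
Its translates by $\CZ$ tile $\CC$. Consequently
$$
j(b):=b+n_\rho(b)
$$
is uniform on $S$, and it has the same walls and wall energies as $b$.

\subsection{Estimates for loop-erased walks}\label{sec:lerw}

The next lemma collects the known results that we need about $\ZZ^2$. Part (a) is \cite[Theorem 5.8]{BM}. Part (b) is \cite[Theorem 6.7]{BM}, transferred from the infinite loop-erased walk by \cite[Corollary 4.5]{Masson}. In both we have inserted Lawler's result \cite{Lawler} that the expected length at scale $r$ is of order $r^{5/4}$, an exponent first found by Kenyon \cite{Kenyon}.

\begin{lemma}\label{lem:lerw}
Let $D\subset\ZZ^2$ be finite, with connected complement. Let $\eta$ be the loop-erasure of a simple random walk started at $x\in D$ and stopped when it leaves $D$. For all $r,\lambda\ge1$:
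\begin{enumerate}
\item[(a)] With probability at least $1-Ce^{-c\lambda}$, at most $\lambda r^{5/4}$ vertices of $\eta$ lie within distance $r$ of $D^c$.
\item[(b)] If $D$ contains the ball $B(x,4r)$, then with probability at least $1-Ce^{-c\sqrt\lambda}$, the path $\eta$ visits at least $r^{5/4}/\lambda$ vertices before it first leaves $B(x,r)$.
\end{enumerate}
\end{lemma}

\subsection{A tiling lemma}

For a spanning tree $T$, define the box of flows
$$
\Theta_T=\bigl\{\vartheta:\ \vartheta(e_v)=-\tfrac12\ \mbox{ for all } v\ne\rho,\quad |\vartheta(e)|<\tfrac12\ \mbox{ for all } e\notin T\bigr\}.
$$
We call $P\Theta_T$ the \emph{tile} of $T$. Everything that follows rests on the next statement.

\begin{lemma}\label{lem:tiling}
Let $\vartheta\in\Theta_T$, and write $j=P\vartheta=\vartheta+\nabla d$ with $d(\rho)=0$. Then $j\in S$, and for every $v$ the minimizer $n_v(j)$ is unique, the wall $\gamma_v(j)$ is the path from $v$ to $\rho$ in $T$, and $W_v(j)=d(v)$.

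The tiles are disjoint and cover $S$ up to a null set. If $j$ is uniform on $S$, then its tree $T$ is uniform, and given $T$ the values $(\vartheta(e))_{e\notin T}$ are independent and uniform in $(-\frac12,\frac12)$.
\end{lemma}

\begin{proof}
For an integer flow $m$ with $\Div m=\one_v-\one_\rho$,
$$
\tfrac12\|j+m\|^2-\tfrac12\|j\|^2=d(v)+\sum_{e\in E}\Bigl(\vartheta(e)m(e)+\tfrac12m(e)^2\Bigr).
$$
A tree edge, directed towards the root, contributes $\frac12m(e)(m(e)-1)$. This is nonnegative, and it vanishes for $m(e)\in\{0,1\}$. Any other edge contributes a positive amount unless $m(e)=0$. The only flow supported on $T$ with the required divergence is the path from $v$ to $\rho$. So this path is the unique minimizer, and the minimum is $d(v)$. The case $v=\rho$ gives $n_\rho(j)=0$, that is, $j\in S$. This proves the first part. It also shows that the tiles are disjoint, since the walls determine $T$.

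Fix $T$, and use the numbers $\langle j,C_e\rangle$, $e\notin T$, as linear coordinates on $\CC$. We have
\begin{equation}\label{eq:coord}
\langle P\vartheta,C_e\rangle=\langle\vartheta,C_e\rangle=\vartheta(e)+\mathrm{const}\qquad(\vartheta\in\Theta_T),
\end{equation}
so in these coordinates the tile is an open unit cube. In the same coordinates, the volume of $S$ is the covolume of $\CZ$, which is $\det(\langle C_e,C_{e'}\rangle)=\tau$. Each of the $\tau$ disjoint tiles thus fills a fraction $1/\tau$ of $S$, and the second part follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ust}]
The first assertion is Lemma \ref{lem:tiling} applied to $j(b)$. The second is Wilson's algorithm. The third is then the theorem of Lawler, Schramm and Werner \cite[Theorem 1.1]{LSW}, which asserts exactly this convergence for the loop-erased walk.
\end{proof}

\begin{remark}\label{rem:left}
The lemma also covers the boundary-induced walls of \cite{SKSR}. Take for $\GG$ a square grid with no vertices merged, and let $v$ and $\rho$ lie on its outer face. Then $n_v$ is the ground state for boundary heights that differ by one on the two arcs between $v$ and $\rho$. The wall is the path between these points in a uniform spanning tree. By Kirchhoff's theorem its expectation is the unit current, which is a gradient. Hence the probability that a face lies to the left of the wall is a discrete harmonic function of the face, with boundary values $0$ and $1$. In the continuum, this harmonic measure is also the left-passage probability of $\mathrm{SLE}_4$.
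\end{remark}

\subsection{The energy of a wall}

Let $G$ be the inverse of the Laplacian $\Div\nabla$ on functions that vanish at $\rho$. Fix a vertex $o\ne\rho$, and put
$$
i=\nabla G(o,\cdot),\qquad R=\|i\|^2=G(o,o),\qquad G_*=\max_vG(v,v).
$$
The flow $i$ is the unit current from $o$ to $\rho$. Every flow $f$ with $\Div f=\one_o-\one_\rho$ satisfies
\begin{equation}\label{eq:current}
Pf=f-i,\qquad \langle f,i\rangle=R\le\|f\|^2 .
\end{equation}

\begin{lemma}\label{lem:energy}
We have $\EE W=R/2$ and $\Var W\le R\,(G_*+1/3)$.
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{lem:tiling}, since $j$ is orthogonal to $i$,
$$
W=d(o)=\langle\nabla d,i\rangle=-\langle\vartheta,i\rangle=\frac J2-\sum_{e\notin T}\vartheta(e)i(e),\qquad J:=\sum_{v\ne\rho}i(e_v).
$$
Given $T$, the sum over $e\notin T$ is centered and has variance at most $R/12$. It remains to show that $\EE J=R$ and $\Var J\le R+4RG_*$.

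Let $B_p$ be the operator in the directed matrix-tree theorem with weights $i(e)^p$. That theorem, with weights $e^{s\,i(e)}$, gives
$$
\EE e^{sJ}=\det\bigl(I+sGB_1+\tfrac{s^2}{2}GB_2+\cdots\bigr).
$$
Hence $\EE J=\tr(GB_1)$ and $\Var J=\tr(GB_2)-\tr\bigl((GB_1)^2\bigr)$. For functions $f,g$ vanishing at $\rho$, grouping the two directions of each edge gives
$$
\langle g,B_1f\rangle=\sum_{e=vv'\in E}(g(v)+g(v'))\,i(e)\nabla f(e),\qquad
\langle g,B_2f\rangle=\sum_{e\in E}i(e)^2\,\nabla g(e)\nabla f(e).
$$
Choose a basis $(f_k)$ of such functions for which the flows $\nabla f_k$ are orthonormal. Then $G=\sum_kf_k\otimes f_k$, and
$$
\tr(GB_1)=\sum_k\langle i,\nabla(f_k^2)\rangle=\sum_kf_k(o)^2=R.
$$
By Bessel's inequality $\sum_k\nabla f_k(e)^2\le1$, so $\tr(GB_2)\le R$. Using it once more, in the index $k$,
$$
\bigl|\tr\bigl((GB_1)^2\bigr)\bigr|\le\sum_{k,l}\langle f_l,B_1f_k\rangle^2\le\sum_l\sum_{e=vv'\in E}(f_l(v)+f_l(v'))^2\,i(e)^2\le4G_*R. \qedhere
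$$
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We return to the box. There $R\asymp G_*\asymp\log L$, so Lemma \ref{lem:energy} gives
\begin{equation}\label{eq:W}
\EE W\asymp\log L,\qquad \EE W^2\le C(\log L)^2 .
\end{equation}
By Theorem \ref{thm:ust} and Lemma \ref{lem:lerw}, used with $r=L$ in part (a) and $r=L/5$ in part (b),
\begin{equation}\label{eq:length}
\EE|\gamma|\asymp L^{5/4}.
\end{equation}

We first prove stability. Let $T$ be the tree of walls of $b$. For a vertex $w$, let $\eta_w$ be the path in $T$ from $w$ until it first meets $\gamma$; it is trivial if $w\in\gamma$. Define
$$
\Sigma=\sum_{(v,w)}\bigl(1+|\eta_w|\bigr)^{3/2},
$$
where the sum is over all directed edges $(v,w)$ with $v\in\gamma\setminus\{\rho\}$. The main step is the following bound, which holds on every graph.

\begin{lemma}\label{lem:pivot}
For all $\delta>0$ we have $\EE\|\gamma^\delta-\gamma\|_1\le5\delta\,\EE\Sigma$.
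\end{lemma}

\begin{proof}
Regard the tiles as subsets of the torus, and follow the segment $b+sP\xi$, $0\le s\le\delta$. Almost surely it changes tile finitely many times, each time crossing the relative interior of a face transversally. The faces of the tile of $T$ correspond to the directed edges $e\notin T$, the face of $e$ being given by $\vartheta(e)=-\frac12$.

\emph{The rate of crossings.} In the coordinates $(\vartheta(e))_{e\notin T}$, the uniform measure on the torus has density $1/\tau$ on the tile. By \eqref{eq:coord}, the coordinate $\vartheta(e)$ moves with velocity $\langle\xi,C_e\rangle$. Since $b+sP\xi$ is uniform for each $s$ and $\xi$, the expected number of exits through the face $(T,e)$ is
\begin{equation}\label{eq:rate}
\frac\delta\tau\,\EE\max\bigl(-\langle\xi,C_e\rangle,0\bigr)=\frac{\delta}{\tau}\sqrt{\frac{|C_e|}{2\pi}} .
\end{equation}

\emph{The next tile.} Write $e=(v,w)$, and let $\vartheta$ lie in the relative interior of the face $(T,e)$. There are two cases.

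Suppose that the path of $T$ from $w$ to $\rho$ avoids $v$. Let $T'$ be obtained from $T$ by replacing $e_v$ with $e$. Then $\vartheta$ also lies in the relative interior of the face $(T',e_v)$.

Otherwise this path begins with $w=w_1,\dots,w_m,v$, and $\vartheta=-\frac12$ all along the directed cycle $C_e$. The flow $\vartheta+C_e$ projects to the same point of the torus, and it equals $-\frac12$ along the reversed cycle. Let $T'$ be obtained from $T$ by adding $e$ and deleting the edge $(w_m,v)$. In $T'$ the path $w_m,\dots,w_1,v$ is directed towards the root. So $\vartheta+C_e$ lies in the relative interior of the face $(T',(v,w_m))$.

In both cases the two faces are parallel, because each is obtained by varying $\vartheta$ outside the subgraph $U=T+e$. As the tiles of $T$ and $T'$ are disjoint, they lie on opposite sides, and the segment enters the tile of $T'$. Note that $T'\subset U$. Note also that the edge leaving a vertex can change only if that vertex is $v$ or a descendant of $v$ in $T$.

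\emph{The crossings that move the wall.} Let $\mathcal U$ be the family of connected spanning subgraphs that have exactly one cycle and contain two different simple paths from $o$ to $\rho$. For $U\in\mathcal U$, these paths split at a vertex $p$ and rejoin at a vertex $q$. Their two arcs between $p$ and $q$ form the cycle of $U$, whose length we denote by $\ell(U)$.

If the wall changes at the crossing $(T,e)$, then $U=T+e$ belongs to $\mathcal U$, and the change has $\ell^1$-norm $\ell(U)$. Moreover, by the last observation, the old wall passes through the tail $v$ of $e$. Since $e$ lies on the arc that the old wall does not use, $v\in\{p,q\}$. So each $U$ arises from at most four pairs $(T,e)$. By \eqref{eq:rate} and the triangle inequality,
$$
\EE\|\gamma^\delta-\gamma\|_1\le\frac{4\delta}{\sqrt{2\pi}}\cdot\frac1\tau\sum_{U\in\mathcal U}\ell(U)^{3/2}.
$$

Finally, for each $U\in\mathcal U$ choose an arc of maximal length, and delete its first edge $(p,w)$. What remains is a spanning tree in which $p\in\gamma\setminus\{\rho\}$, and in which $\eta_w$ is the rest of the chosen arc. Hence $\ell(U)\le2(1+|\eta_w|)$. The tree and the deleted edge determine $U$, so
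$$
\frac1\tau\sum_{U\in\mathcal U}\ell(U)^{3/2}\le2^{3/2}\,\EE\Sigma .
$$
The lemma follows, since $4\cdot2^{3/2}/\sqrt{2\pi}<5$.
\end{proof}

To use this bound we need the size of $\Sigma$ in the box.

\begin{lemma}\label{lem:sigma}
We have $\EE\Sigma\le CL^{15/8}(\log L)^{7/2}$.
\end{lemma}

\begin{proof}
We view all paths as paths in $\ZZ^2$. For $r$ a power of two, partition $\ZZ^2$ into squares of side $r$, and let $N_r$ be the number of those met by $\gamma$. We first claim that for $r\le L$,
\begin{equation}\label{eq:boxes}
\EE N_r\le C(L/r)^{5/4}(\log L)^2 .
\end{equation}
At most $CL/r$ of the squares that meet $\gamma$ are within distance $4r$ of $\Lambda^c$. For the others, apply Lemma \ref{lem:lerw}(b) with $\lambda=C(\log L)^2$ and take a union bound. With probability at least $1-L^{-10}$, for every $x$ with $B(x,4r)\subset\Lambda$, the path $\gamma_x$ has at least $cr^{5/4}(\log L)^{-2}$ vertices in $B(x,r)$. If $x\in\gamma$, these vertices belong to $\gamma$. Each vertex is within distance $r$ of a bounded number of squares. So on this event
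$$
N_r\le C|\gamma|\,r^{-5/4}(\log L)^2+CL/r,
$$
and \eqref{eq:boxes} follows from \eqref{eq:length}.

For each term $(v,w)$ of $\Sigma$, let $r(v,w)\in[1,3L]$ be the largest distance from $v$ to a vertex of $\eta_w$. Given $\gamma$, the path $\eta_w$ is a loop-erased walk stopped on leaving $D=\Lambda\setminus\gamma$. The complement of $D$ is connected and contains $v$. We apply Lemma \ref{lem:lerw}(a), with $\lambda=C\log L$, to every term and every dyadic scale. With probability at least $1-L^{-10}$,
$$
1+|\eta_w|\le C\,r(v,w)^{5/4}\log L\qquad\mbox{for all terms }(v,w).
$$
Always $\Sigma\le CL^5$. Therefore, if $M_r$ is the number of terms with $r(v,w)\ge r$,
\begin{equation}\label{eq:dyadic}
\EE\Sigma\le C+C(\log L)^{3/2}\sum_{r\le3L\text{ dyadic}}r^{15/8}\,\EE M_r .
\end{equation}

For $r\le8$ we use $M_r\le4|\gamma|$. For $r\ge16$, let $Q$ be a square of side $r/8$ in our partition, and let $3Q$ be the concentric square three times as wide. If $v\in\gamma\cap Q$ and $r(v,w)\ge r$, then the random walk that generates $\eta_w$ leaves $3Q$ before it hits $\gamma\cap Q$. Sum the probability of the latter event over $v\in\gamma\cap Q$ and over the neighbors $w$ of $v$. The result is the effective conductance in $\ZZ^2$ between $\gamma\cap Q$ and $(3Q)^c$. This is at most the conductance between $Q$ and $(3Q)^c$, which is bounded by a constant. Hence $\EE[M_r\mid\gamma]\le CN_{r/8}$.

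In all cases, then, $\EE M_r\le C(L/r)^{5/4}(\log L)^2$. Inserting this in \eqref{eq:dyadic} leaves a geometric sum with terms $L^{5/4}r^{5/8}$, and the lemma follows.
\end{proof}

Lemmas \ref{lem:pivot} and \ref{lem:sigma}, together with \eqref{eq:length}, prove \eqref{eq:stable}. We turn to chaos. The next lemma again holds on every graph.

\begin{lemma}\label{lem:convex}
For all $\eps,\delta\in(0,1]$,
$$
\EE|\langle\gamma,\gamma^\delta\rangle|\le R+\frac{C}{\eps\delta}\bigl(\EE W^2\cdot\EE|\gamma|\bigr)^{1/2}+C\eps\,\EE|\gamma| .
$$
\end{lemma}

\begin{proof}
Condition on $b$, and write $\EE_b$ for the conditional expectation. Set
$$
\ell=|\gamma|,\qquad \beta=P\gamma,\qquad h=\eps\delta/\sqrt\ell,\qquad x=b+\delta P\xi,\qquad x'=x+h\beta .
$$
Then $\|\beta\|^2\le\ell$, and by \eqref{eq:current},
\begin{equation}\label{eq:shift}
\langle\gamma^\delta,\beta\rangle=\langle\gamma^\delta,\gamma\rangle-R,\qquad R\le\ell .
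\end{equation}
The vector $x$ is Gaussian in $\CC$ with covariance $\delta^2I$, and $x'$ is its translate by a vector of norm at most $\eps\delta$. So the density $Z$ of the law of $x'$ with respect to that of $x$ satisfies
\begin{equation}\label{eq:density}
\EE_b\bigl(Z(x)-1\bigr)^2\le e^{\eps^2}-1\le2\eps^2 .
\end{equation}

For $v\in\{o,\rho\}$ and $y\in\CC$, put
$$
F_v(y)=\min\bigl\{\tfrac12\|n\|^2+\langle n,y\rangle:\ n\mbox{ an integer flow},\ \Div n=\one_v-\one_\rho\bigr\}.
$$
This function is concave, the minimum is attained at $n_v(y)$, and $W_o=F_o-F_\rho$. Testing $F_v(x')$ with $n_v(x)$, and $F_v(x)$ with $n_v(x')$, gives
$$
0\le\langle n_v(x),\beta\rangle-\frac{F_v(x')-F_v(x)}{h}\le\langle n_v(x)-n_v(x'),\beta\rangle .
$$
Define $\Phi_v(y)=\langle n_v(y)+y,\beta\rangle$. The right-hand side above equals $\Phi_v(x)-\Phi_v(x')+h\|\beta\|^2$, and $h\|\beta\|^2\le\eps\ell$. Since $\gamma^\delta=n_o(x)-n_\rho(x)$, comparing the two values of $v$ yields
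\begin{equation}\label{eq:concave}
|\langle\gamma^\delta,\beta\rangle|\le\frac{|W_o(x)|+|W_o(x')|}{h}+\sum_{v\in\{o,\rho\}}\bigl(\Phi_v(x)-\Phi_v(x')\bigr)+2\eps\ell .
\end{equation}

We next bound $\Phi_v(x)$. Almost surely, Lemma \ref{lem:tiling} lets us write $j(x)=\vartheta+\nabla d$, with $\|\vartheta\|_\infty\le\frac12$ and $d(o)-d(\rho)=W_o(x)$. As $j(x)\in\CC$,
$$
|\Phi_\rho(x)|=|\langle j(x),\gamma\rangle|=|\langle\vartheta,\gamma\rangle+W_o(x)|\le\ell/2+|W_o(x)| .
$$
By \eqref{eq:shift}, $|\Phi_o(x)-\Phi_\rho(x)|=|\langle\gamma^\delta,\beta\rangle|\le2\ell$. Let $\omega=(\EE_bW_o(x)^2)^{1/2}$. Then \eqref{eq:density} and the Cauchy--Schwarz inequality give
$$
\EE_b\bigl[\Phi_v(x)-\Phi_v(x')\bigr]=\EE_b\bigl[(1-Z(x))\Phi_v(x)\bigr]\le2\eps(3\ell+\omega),\qquad \EE_b|W_o(x')|\le2\omega .
$$
We insert these bounds in \eqref{eq:concave} and use \eqref{eq:shift}. Since $\eps\omega\le\omega\sqrt\ell/(\eps\delta)$, we obtain
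$$
\EE_b|\langle\gamma,\gamma^\delta\rangle|\le R+\frac{C\omega\sqrt\ell}{\eps\delta}+C\eps\ell .
$$
Without the conditioning, $x$ is uniform on the torus, so $\EE\omega^2=\EE W^2$. Averaging over $b$ and applying Cauchy--Schwarz once more proves the lemma.
\end{proof}

Now put $s=\delta L^{5/8}$. If $s\le\log L$, then \eqref{eq:chaos} is trivial, because $|\langle\gamma,\gamma^\delta\rangle|\le|\gamma|$. Otherwise Lemma \ref{lem:convex}, with \eqref{eq:W} and \eqref{eq:length}, shows that for every $\eps\in(0,1]$,
$$
\frac{\EE|\langle\gamma,\gamma^\delta\rangle|}{\EE|\gamma|}\le C\left(\frac{\log L}{\eps s}+\eps\right).
$$
The choice $\eps=(\log L/s)^{1/2}$ gives \eqref{eq:chaos}, and Theorem \ref{thm:main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:ground}]
Fix an integer flow $m$ with $\Div m=\one_o-\one_\rho$, and write $y^*=-y-Pm$ for $y\in\CC$. The map $n\mapsto m-n$ exchanges the two divergence constraints, and $\|(m-n)+(-y-m)\|=\|n+y\|$. Since minimizers depend only on the projection of the disorder,
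$$
n_o(y^*)=m-n_\rho(y),\qquad n_\rho(y^*)=m-n_o(y),\qquad\gamma_o(y^*)=\gamma_o(y).
$$
The pairs $(b,b^\delta)$ and $(b^*,(b^\delta)^*)$ have the same law, modulo simultaneous translation by $\CZ$. Hence
$$
\EE\langle n_\rho(b^\delta)-n_\rho(b),\gamma\rangle=-\EE\langle n_o(b^\delta)-n_o(b),\gamma\rangle .
$$
The two sides add up to $\EE\langle\gamma-\gamma^\delta,\gamma\rangle$, so each equals $\frac12\EE\langle\gamma-\gamma^\delta,\gamma\rangle$. For $\zeta>5/8$ this is $o(\EE|\gamma|)$ by \eqref{eq:stable}. For $\zeta<5/8$ it is $(\frac12+o(1))\EE|\gamma|$ by \eqref{eq:chaos}.
\end{proof}

\end{document}
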